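\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cK}{\mathscr K}
\newcommand{\cL}{\mathscr L}
\newcommand{\cM}{\mathscr M}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cS}{\mathscr S}
\newcommand{\cT}{\mathscr T}
\newcommand{\cU}{\mathscr U}
\newcommand{\bK}{\mathbf K}
\newcommand{\ve}{\varepsilon}
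\DeclareMathOperator{\Ind}{Index}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Thom}{Thom}
\DeclareMathOperator{\ev}{ev}

\title{The twisted longitudinal index theorem for Lie groupoids with isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The topological index of Connes and Skandalis, and its twisted version due to Carrillo Rouse and Wang, require a Lie groupoid with injective anchor. We define a topological index for every Hausdorff Lie groupoid with a twisting, and prove that it equals the analytic index. It is again composed of a Thom map, a Morita equivalence, an open inclusion and an inverse Bott map. The auxiliary Euclidean space is replaced by a Hilbert space on which the groupoid acts.

The theorem includes the non-Hausdorff groupoids with injective anchor. It holds with arbitrary coefficient algebras and relative to a proper subgroupoid. In this form it computes the equivariant family index of every proper action of a Hausdorff Lie groupoid, with no hypothesis on equivariant vector bundles.
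\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G\rightrightarrows M$ be a Lie groupoid with Lie algebroid $A$. Let $\sigma$ be a twisting on $G$, that is, a principal $PU(H)$-bundle over $M$ on which $G$ acts. The tangent groupoid deforms $G$ to $A$ and produces an analytic index morphism
\[
\Ind_a:K^*(A^*,\sigma)\longrightarrow K^*(G,\sigma).
\]
See \cite{MP} for the untwisted case and \cite{CW1} for the twisted one. This construction needs no hypothesis on $G$.

The topological index has a much smaller domain. Connes and Skandalis \cite{CS}, extending \cite{AS}, define it for the holonomy groupoid $G$ of a regular foliation $(M,F)$. After $M$ is embedded in $\R^n$, the normal bundle to the leaves becomes a transversal $T$ of the groupoid $G\times\R^n$. One then composes four maps:
\begin{enumerate}
\item the Thom isomorphism from $K^*(F^*)$ to $K^*(T)$;
\item the Morita equivalence between $T$ and an open subgroupoid of $G\times\R^n$;
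\item the inclusion of this open subgroupoid;
\item the inverse of the Bott map.
\end{enumerate}
Their longitudinal index theorem says that the result is $\Ind_a$. Carrillo Rouse and Wang \cite{CW1} proved it for foliations with a twisting. Antonini, Azzali and Skandalis \cite[\S3.1]{AAS} recently gave a proof for all Lie groupoids with injective anchor. The construction cannot go further. An isotropy group of positive dimension in $G$ persists in $G\times\R^n$, and then step (2) fails.

In the presence of such isotropy, topological indices have been found for special classes. Examples are the groupoids of manifolds with corners \cite{MN} and the proper groupoids with enough equivariant vector bundles \cite{EM}. Emerson and Meyer \cite[Introduction]{EM} exhibit a bundle of tori over the circle to which the embedding method does not apply, and they leave open the construction of a topological index for it. Wrong way functoriality is by now known for general Lie groupoids \cite{CW2,CK}. It gives an index theorem when a topological index is available, but its pushforward maps are themselves deformation indices.

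We remove the condition on the anchor. We replace $\R^n$ by a Hilbert space $E$ on which $G$ acts in such a way that the isotropy Lie algebras move some section of $M\times E$. The regular representation provides such an action. The role of $C_0(\R^n)$ is played by the algebra $\cA(E)$ of Higson, Kasparov and Trout \cite{HKT}. Its centre contains the functions on a locally compact space, and in that space we find a transversal with a tubular neighbourhood. The four steps above then make sense and define a morphism $\Ind_t$ (Definition \ref{def:top}).

\begin{theorem}\label{thm:A}
Let $G$ be a Lie groupoid with a twisting $\sigma$. Assume that $G$ is Hausdorff, or that its anchor is injective, or more generally that $G$ has a morphism to a Hausdorff Lie groupoid which is injective on isotropy Lie algebras. Then the topological index is defined, and
\[
\Ind_a=\Ind_t:K^*(A^*,\sigma)\longrightarrow K^*(G,\sigma).
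\]
\end{theorem}

For a foliation one may take $E$ finite dimensional with trivial action, and this gives back the theorems of \cite{CS,CW1}. Theorem \ref{thm:A} applies also to all actions of Lie groups, to all bundles of Lie groups with Hausdorff total space, and to the almost regular singular foliations of Debord \cite{De} whose holonomy groupoid is Hausdorff.

The proof gives more. The twisting can be replaced by any $G$-$C^*$-algebra, and the unit space by any proper subgroupoid containing it.

\begin{theorem}\label{thm:B}
Let $G$ be a Hausdorff Lie groupoid, $L\subset G$ a proper Lie subgroupoid containing all units, $\nu=AG/AL$, and $D$ a separable $G$-$C^*$-algebra. Then the topological index is defined, and
\[
\Ind_a=\Ind_t:K_*\bigl((D\otimes_MC_0(\nu^*))\rtimes L\bigr)\longrightarrow K_*(D\rtimes G).
\]
\end{theorem}

As a consequence, the equivariant family index of every proper $G$-manifold is a topological index (Corollary \ref{cor:family}). This covers Dirac induction for Lie groups, the example of Emerson and Meyer, and all the cycles of the twisted geometric assembly map of \cite{CW2}. To our knowledge no topological index was known in this generality.

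Several ingredients come from earlier work. The algebra $\cA(E)$, its centre and its Bott periodicity are due to Higson, Kasparov and Trout \cite{HKT,HK}. Tu \cite{Tu} adapted them to Hausdorff groupoids, and Trout \cite{Tr} proved a Thom isomorphism in infinite rank. We need periodicity for possibly non-Hausdorff groupoids, with an inverse which is natural for affine actions, so we prove it in Section \ref{sec:bott}. The proof uses quantization as in \cite{ENN}, the Bott--Dirac operator as in \cite{HKT}, and Atiyah's rotation trick \cite{At}. In place of the rescaled operators and asymptotic morphisms of \cite{HK}, it uses a filtration by ideals with contractible quotients, which we have not seen elsewhere. Finally, the idea of letting the tangent groupoid act through a cocycle divided by $t$ comes from Connes' proof of the Atiyah--Singer theorem \cite[II.5]{Co}. The limits of the method are stated in Section \ref{sec:further}.

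\section{Twistings and coefficient algebras on Lie groupoids}

\subsection{Crossed products}

Lie groupoids are second countable, with Hausdorff unit space and Hausdorff fibres. The space of arrows need not be Hausdorff. We write $r,s$ for the range and source maps and $G^x=r^{-1}(x)$, and we identify $A_x$ with $T_xG^x$.

A \emph{$G$-algebra} is a separable $C_0(M)$-algebra with a continuous action of $G$. All algebras are ungraded, and all crossed products are full. Equalities in the K-theory of the full crossed product pass to the reduced one. We use the following standard facts on locally compact, locally Hausdorff groupoids with Haar system; see \cite{Re,MW}.

\begin{enumerate}
\item[(C1)] The functor $D\mapsto D\rtimes G$ is exact. It commutes with increasing unions of invariant ideals and with tensor products by commutative algebras with trivial action. It preserves equivariant Morita equivalence. If $Z$ is a $G$-space and $D$ is equivariantly a $C_0(Z)$-algebra, then $D\rtimes G=D\rtimes(G\ltimes Z)$.

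\item[(C2)] If $\cU$ is an open subgroupoid of $\cG$ and $\cB$ is a $\cG$-algebra, extension by zero is a homomorphism $\cB\rtimes\cU\to\cB\rtimes\cG$. We write $j_!$ for the induced map in K-theory. Here and in (C3), coefficients are restricted to the relevant unit space.

\item[(C3)] (Renault's equivalence theorem, \cite[Theorem 5.5]{MW}.) Let $\cU,\cL\subset\cG$ be subgroupoids with Haar systems. Let $Y\subset\cG$ be a $(\cU,\cL)$-equivalence for left and right multiplication. Then the compactly supported sections of $s^*\cB$ over $Y$ complete to a Morita equivalence. We denote the resulting isomorphism by
\[
\cM:K_*(\cB\rtimes\cL)\longrightarrow K_*(\cB\rtimes\cU).
\]
\end{enumerate}

The actions and inner products in (C3) are given by convolution. Hence $\cM$ is natural for homomorphisms of coefficient algebras, for restriction to closed invariant sets, and for extension by zero from a smaller open triple $(\cU',Y',\cL')$. Indeed, each of these operations gives a homomorphism of linking algebras.

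\subsection{Twistings}\label{ss:twist}

A twisting $\sigma$ determines a bundle of algebras of compact operators over $M$, with an action of $G$. Let $D_\sigma$ be its algebra of sections. The twisted algebra $C^*(G,\sigma)$ is Morita equivalent to $D_\sigma\rtimes G$, compatibly with restriction to closed invariant sets \cite{TXL}. (Depending on the sign convention, one uses the conjugate bundle.) Thus
\[
K^*(G,\sigma)=K_*(D_\sigma\rtimes G),\qquad K^*(A^*,\sigma)=K_*(D_\sigma\otimes_MC_0(A^*)).
\]
From now on we work with an arbitrary $G$-algebra $D$.

\section{The analytic index morphism}\label{sec:an}

\begin{definition}
A \emph{pair} $(G,L)$ consists of a Lie groupoid $G\rightrightarrows M$ and an embedded Lie subgroupoid $L\rightrightarrows M$ which is Hausdorff and proper.
\end{definition}

The basic example is $L=M$. The fibre of $\nu=AG/AL$ at $x$ is the tangent space of $G^x/L$ at its base point, so $L$ acts on $\nu$.

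We identify $\nu$ with a smooth complement of $AL$ in $A$. We fix a smooth map $\exp$ from a neighbourhood of the zero section of $\nu$ to $G$, which sends $\nu_x$ into $G^x$, sends $0_x$ to $x$, and has the inclusion $\nu_x\subset A_x$ as its derivative at $0_x$.

The deformation to the normal cone of $L$ in $G$ is a Lie groupoid \cite{HS}
\[
G^T=(\nu\rtimes L)\times\{0\}\ \sqcup\ G\times\R^*\ \rightrightarrows\ M\times\R .
\]
The product in $\nu\rtimes L$ is $(X,l)(X',l')=(X+lX',ll')$. Local charts near $t=0$ are given by
\begin{equation}\label{eq:chart}
(X,l,t)\longmapsto(\exp(tX)\,l,\,t)\quad(t\ne0),\qquad (X,l,0)\longmapsto(X,l,0).
\end{equation}
There is a morphism $G^T\to G$, given by $(\gamma,t)\mapsto\gamma$ and $(X,l,0)\mapsto l$. Through it, $D[0,1]=C[0,1]\otimes D$ is a $G^T$-algebra. We have an exact sequence
\[
0\longrightarrow C_0(0,1]\otimes(D\rtimes G)\longrightarrow D[0,1]\rtimes G^T\xrightarrow{\ \ev_0\ }D\rtimes(\nu\rtimes L)\longrightarrow0,
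\]
so $\ev_0$ is invertible in K-theory. The Fourier transform $\hat f(\eta)=\int e^{-i\eta(X)}f(X)\,dX$ identifies the quotient with $(D\otimes_MC_0(\nu^*))\rtimes L$. We write $K^*_L(\nu^*;D)$ for the K-theory of this algebra.

\begin{definition}
The \emph{analytic index} of the pair $(G,L)$ with coefficients in $D$ is
\[
\Ind_a=(\ev_1)_*\circ(\ev_0)_*^{-1}\circ\mathrm{Fourier}^{-1}:K^*_L(\nu^*;D)\longrightarrow K_*(D\rtimes G).
\]
\end{definition}

This is the deformation index of Hilsum and Skandalis \cite{HS}. Take $L=M$ and $D=D_\sigma$. The deformation groupoid used in \cite{CW1} is the central extension attached to the pull-back of $\sigma$ to $G^T$. So by \S\ref{ss:twist} the twisted analytic index of \cite{CW1} is $\Ind_a$ followed by the map to the reduced algebra.

\section{Bott periodicity for a groupoid acting on a Hilbert space}\label{sec:bott}

In this section $E$ and $E'$ are separable real Hilbert spaces, possibly of finite dimension. The orthogonal group $O(E)$ and the group $\Isom(E)=E\rtimes O(E)$ carry the topology of pointwise convergence. We put $\cS=C_0(\R)$, with variable $\tau$.

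\subsection{The algebra of a Hilbert space}

Let $V$ be a finite dimensional Euclidean space. We write the points of $V_\C=V\otimes\C$ as $z=y+i\xi$. Let $\Lambda_V$ be the exterior algebra of $V_\C$, let $\ve_V$ be its parity operator, and let $e(z)$ denote exterior multiplication. The operator $c_V(z)=e(z)+e(z)^*$ anticommutes with $\ve_V$ and has square $|z|^2$. We identify $\Lambda_V\otimes\Lambda_W$ with $\Lambda_{V\oplus W}$ by the exterior product. Then
\begin{equation}\label{eq:assoc}
c_{V\oplus W}+\tau\ve_{V\oplus W}=c_V\otimes1+\ve_V\otimes(c_W+\tau\ve_W).
\end{equation}
Put $\cA(V)=C_0(V_\C,\End\Lambda_V)\otimes\cS$, and define
\[
\cA(V)\longrightarrow\cA(V\oplus W),\qquad k\otimes f\longmapsto k\otimes f(c_W+\tau\ve_W).
\]
This map substitutes the operator $c_W+\tau\ve_W$ for the variable $\tau$. By \eqref{eq:assoc} these maps compose, and we set
\[
\cA(E)=\varinjlim\cA(V),
\]
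where $V$ runs over the finite dimensional subspaces of $E$. This is the algebra of \cite{HKT} for $E_\C$, with its grading forgotten. The \emph{Bott map} is the canonical homomorphism $\beta:\cS=\cA(0)\to\cA(E)$.

The group $\Isom(E)$ acts on $\cA(E)$. An orthogonal map $u$ sends $\cA(V)$ to $\cA(uV)$. A translation by $w\in E$ acts on $\cA(V)$, for $V\ni w$, by translating $y$. The Bott map is equivariant for $O(E)$.

Let
\[
\hat E=\{\zeta=(z,\rho)\in E_\C\times[0,\infty):|z|^2\le\rho\},
\]
where $E_\C$ has the weak topology. The sets $\{\rho\le c\}$ are compact, so $\hat E$ is locally compact, Hausdorff and second countable. For $\phi\in C_0(\hat V)$, the function $\phi(z,|z|^2+\tau^2)$ is central in $\cA(V)$. These elements are compatible with the connecting maps and with the projections $\hat E\to\hat V$. So $\cA(E)$ is a $C_0(\hat E)$-algebra, as in \cite{HK}. The corresponding action of $\Isom(E)$ on $\hat E$ is continuous, and a translation acts by $(z,\rho)\mapsto(z+w,\rho+2\langle y,w\rangle+|w|^2)$. The function
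\begin{equation}\label{eq:dist}
d(\zeta,w)^2=\rho-2\langle y,w\rangle+|w|^2\ \ge\ |y-w|^2
\end{equation}
is continuous on $\hat E\times E$ and invariant under $\Isom(E)$.

The dilations of $(z,\tau)$ commute with the connecting maps and with $O(E)$. Polar coordinates therefore give an $O(E)$-equivariant isomorphism
\begin{equation}\label{eq:polar}
\cA(E)|_{\rho>0}\cong C_0(0,\infty)\otimes\cA(E)|_{\rho=1}.
\end{equation}
Call an algebra a \emph{cone} if it is equivariantly isomorphic to $C_0[0,1)\otimes C$ for some $C$. By \eqref{eq:polar}, $\cA(E)|_{a\le\rho<a'}$ is a cone whenever $0<a<a'\le\infty$.

\subsection{Quantization}

Let $\cT(V)$ be the $C^*$-algebra of the tangent groupoid of the manifold $V$, with parameter $\hbar\in[0,1]$. It is the crossed product of $C_0(V\times[0,1])$ by the action $y\mapsto y+\hbar X'$ of $X'\in V$. It is a continuous field, constant over $(0,1]$ with fibre $\cK(L^2V)$, and with fibre $C_0(V_\C)$ at $0$. Put $p=-i\partial/\partial y$. The field is generated by the sections $\varphi(y,\hbar)\,h(\hbar p,\hbar)$ with $\varphi,h\in C_0(V\times[0,1])$. Such a section has the value $\varphi(y,0)h(\xi,0)$ at $\hbar=0$.

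On $\cF(V)=L^2(V,\Lambda_V)$ consider the Bott--Dirac operator
\[
B_V=\sum_j e_j\,(y_j+\hbar\partial_j)+e_j^*\,(y_j-\hbar\partial_j)\qquad(\hbar>0),
\]
where the $e_j$ are the exterior multiplications by an orthonormal basis. It anticommutes with $\ve_V$ and satisfies the analogue of \eqref{eq:assoc}. With $n=\dim V$,
\[
B_V^2=-\hbar^2\Delta+|y|^2+\hbar(2\deg-n).
\]
Its kernel is spanned by a unit vector $\omega_V$ of degree $0$, a positive multiple of $e^{-|y|^2/2\hbar}$. On the orthogonal complement of $\omega_V$ we have
\begin{equation}\label{eq:gap}
B_V^2\ge2\hbar .
\end{equation}

\begin{lemma}\label{lem:mehler}
For $f\in\cS$, the family $f(B_V+\tau\ve_V)$ belongs to $\cT(V)\otimes\End\Lambda_V\otimes\cS$. Its value at $\hbar=0$ is $f(c_V+\tau\ve_V)$.
\end{lemma}

\begin{proof}
It suffices to treat the generators $e^{-u^2}$ and $ue^{-u^2}$ of $\cS$. We have $(B_V+\tau\ve_V)^2=B_V^2+\tau^2$. Mehler's formula reads
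\[
e^{-B_V^2}=e^{-a_1|y|^2}\,e^{-a_2|\hbar p|^2}\,e^{-a_1|y|^2}\,e^{\hbar(n-2\deg)},\qquad
a_1=\frac{\tanh\hbar}{2\hbar},\quad a_2=\frac{\sinh2\hbar}{2\hbar}.
\]
At $\hbar=0$ the coefficients extend continuously, with $a_1=1/2$ and $a_2=1$. This settles the first generator. For the second, multiply on the left by $B_V+\tau\ve_V$ and use
$\hbar\partial_j\,e^{-a_1|y|^2}=e^{-a_1|y|^2}(\hbar\partial_j-2a_1\hbar y_j)$.
\end{proof}

For the rotation trick we quantize only the first summand of $E\oplus E'$. For finite dimensional subspaces $V\subset E$ and $V'\subset E'$, put
\[
\cQ(V,V')=\cT(V)\otimes C_0(V'_\C,\End\Lambda_{V\oplus V'})\otimes\cS .
\]
To enlarge $V'$ by $W'$, substitute $c_{W'}+\tau\ve_{W'}$ for $\tau$. To enlarge $V$ by $W$, substitute $B_W+\tau\ve_W$ for $\tau$, at each value of $\hbar$. This is possible by Lemma \ref{lem:mehler}. By \eqref{eq:assoc} and its analogue for $B$, we obtain an inductive system. Its maps are injective, as one sees by restricting to the origin of $W'_\C$ and compressing to $\Lambda^0_{W'}$ and $\omega_W$.

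Let $\cQ(E,E')$ be the limit. Its fibre at $\hbar=0$ is $\cA(E\oplus E')$. We denote its fibre at $\hbar=1$ by $\cQ_1(E,E')$. Note that $\cQ(0,E')=C[0,1]\otimes\cA(E')$.

We also form the full Hilbert $C_0(0,1]$-module
\[
\cF=\varinjlim C_0\bigl((0,1],\cF(V)\bigr),\qquad\text{with connecting maps }\ \psi\longmapsto\psi\otimes\omega_W .
\]
Its fibre at $\hbar=1$ is a Hilbert space $\cF_1$. The vectors $\omega_V$ define an $O(E)$-invariant unit vector $\omega\in\cF_1$.

The group $\Gamma=\Isom(E)\times O(E')$ acts on $\cQ(E,E')$ in the same way as above. The group $\Isom(E)$ acts on $\cF$ by unitaries.

\begin{lemma}\label{lem:cont}
These actions are continuous, and so is the action of $\Isom(E)$ on $\cA(E)$.
\end{lemma}

\begin{proof}
We treat $\Isom(E)$ acting on $\cQ(E,E')$; the other cases are the same. Let $a\in\cQ(V,V')$ and $g_n\to1$. The element $g_na$ depends only on $g_n|_V$. Fix a subspace $V_1\supset V$ of dimension $\min(2\dim V+1,\dim E)$. Choose $u_n\in O(E)$ which fixes $V$ pointwise and satisfies $u_ng_n(V)\subset V_1$. Then $\|g_na-a\|=\|u_ng_na-a\|$. The maps $u_ng_n|_V$ converge to the inclusion of $V$, so they extend to elements of $\Isom(V_1)$ which converge to $1$. Since $\Isom(V_1)$ acts continuously on $\cQ(V_1,V')$, the norm tends to $0$.
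\end{proof}

It follows that these algebras are separable. They are nuclear, as inductive limits of type I algebras.

\subsection{The filtration}

Fix a continuous morphism $G\to\Gamma$ and a $G$-algebra $D$. For a nuclear $\Gamma$-algebra $C$ put
\[
\bK(C)=K_*\bigl((D\otimes C)\rtimes G\bigr).
\]
By (C1), $\bK$ has six-term exact sequences, is homotopy invariant and Morita invariant, and commutes with increasing unions of ideals. It vanishes on cones. In particular $\cA(E')|_{\rho<2}\subset\cA(E')$ induces an isomorphism on $\bK$.

\begin{proposition}\label{prop:filt}
\leavevmode
\begin{enumerate}
\item The map $\ev_0:\cQ(E,E')\to\cA(E\oplus E')$ induces an isomorphism on $\bK$.
\item The algebra $\cK(\cF_1)\otimes\cA(E')|_{\rho<2}$ is a $\Gamma$-invariant ideal of $\cQ_1(E,E')$. Its inclusion induces an isomorphism on $\bK$.
\end{enumerate}
\end{proposition}

\begin{proof}
The kernel $J$ of $\ev_0$ is the limit of the algebras
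\[
J(V,V')=C_0\bigl((0,1]\times V'_\C\times\R,\ \cK(\cF(V))\otimes\End\Lambda_{V'}\bigr).
\]
Put $\rho=|z'|^2+\tau^2$. For $k\ge0$, let $J_k(V,V')$ be the ideal of functions vanishing where $\rho\ge2k\hbar$. Thus $J_0(V,V')=0$.

Enlarging $V'$ commutes with multiplication by functions of $(\hbar,\rho)$, so it preserves these ideals. Enlarging $V$ by $W$ sends a function $a$ to
\[
(\hbar,z',\tau)\longmapsto\sum_\lambda a(\hbar,z',\lambda)\otimes P_\lambda ,
\]
where the $P_\lambda$ are the spectral projections of $B_W+\tau\ve_W$. The vector $\omega_W$ has eigenvalue $\tau$. By \eqref{eq:gap}, all other eigenvalues satisfy $\lambda^2\ge\tau^2+2\hbar$.

Suppose that $a\in J_{k+1}(V,V')$. It follows that the image of $a$ vanishes where $\rho\ge2(k+1)\hbar$. It also follows that on the region
\[
R_k=\{2k\hbar\le\rho<2(k+1)\hbar\}
\]
the image is simply $a\otimes P_{\omega_W}$, where $P_{\omega_W}$ projects onto $\omega_W$.

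So the limits $J_k$ are $\Gamma$-invariant ideals with dense union in $J$. The quotient $J_{k+1}/J_k$ is the limit of the restrictions to $R_k$. On these restrictions, enlarging $V$ is the connecting map of $\cK(\cF)$, and enlarging $V'$ is that of $\cA(E')$. No sign arises from reordering the tensor factors, because $\omega_W$ has degree $0$. Hence, equivariantly,
\begin{equation}\label{eq:subq}
J_{k+1}/J_k\cong\bigl(\cK(\cF)\otimes\cA(E')\bigr)\big|_{R_k}.
\end{equation}

(1) The algebra \eqref{eq:subq} is equivariantly Morita equivalent to $(C_0(0,1]\otimes\cA(E'))|_{R_k}$. Dilation by $\sqrt\hbar$ identifies the latter with $C_0(0,1]\otimes\cA(E')|_{2k\le\rho<2k+2}$, which is a cone. By induction $\bK(J_k)=0$ for all $k$. Hence $\bK(J)=0$.

(2) At $\hbar=1$ we obtain ideals $I_k$ with dense union in $\cQ_1(E,E')$, and
\[
I_{k+1}/I_k\cong\cK(\cF_1)\otimes\cA(E')|_{2k\le\rho<2k+2}.
\]
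For $k=0$ this is the ideal in the statement. For $k\ge1$ it is a cone, by \eqref{eq:polar}.
\end{proof}

Write $q=(\ev_1)_*(\ev_0)_*^{-1}$. Taking $E'=0$, we define
\begin{equation}\label{eq:alpha}
\alpha:\bK(\cA(E))\xrightarrow{\ q\ }\bK(\cQ_1(E,0))\cong\bK\bigl(\cK(\cF_1)\otimes\cS|_{\tau^2<2}\bigr)\cong\bK(\cS|_{\tau^2<2})\cong\bK(\cS).
\end{equation}
The middle isomorphism is the Morita equivalence given by $\cF_1$. The map $\alpha$ is defined for every continuous morphism $G\to\Isom(E)$. It is built from $\Isom(E)$-equivariant homomorphisms and bimodules, so it commutes with restriction to closed invariant subsets of $M$.

\begin{theorem}[Bott periodicity]\label{thm:bott}
For every continuous morphism $G\to O(E)$, the map $\beta_*:\bK(\cS)\to\bK(\cA(E))$ is an isomorphism, with inverse $\alpha$.
\end{theorem}

\begin{proof}
Let $E'$ be either $0$ or a second copy of $E$, with the same action of $G$. Consider the canonical map
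\[
j':\cA(E')=\cQ_1(0,E')\longrightarrow\cQ_1(E,E').
\]
On the ideal where $\rho<2$ it is $a\mapsto P_\omega\otimes a$. Since $\omega$ is invariant, this map implements the Morita equivalence given by $\cF_1$. By Proposition \ref{prop:filt}(2), $j'_*$ is an isomorphism.

The inclusion $i':\cA(E')\to\cA(E\oplus E')$ lifts to $\cQ(E,E')$ through $\cQ(0,E')$. Therefore $q\,i'_*=j'_*$. For $E'=0$ write $\beta_1$ instead of $j'$. We have shown that $q\beta_*=\beta_{1*}$ and $\alpha=\beta_{1*}^{-1}q$. Hence $\alpha\beta_*=1$.

Now let $E'=E$. Let $i:\cA(E)\to\cA(E\oplus E')$ and $j:\cQ_1(E,0)\to\cQ_1(E,E')$ be the canonical maps. Then $q\,i_*=j_*q$ and $j\beta_1=j'\beta$. The rotations of $E\oplus E'$ commute with $G$, so $i$ and $i'$ are equivariantly homotopic. Thus
\[
j'_*=q\,i'_*=q\,i_*=j_*q=j_*\beta_{1*}\alpha=j'_*\beta_*\alpha .
\]
Since $j'_*$ is injective, $\beta_*\alpha=1$.
\end{proof}

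\section{The longitudinal index theorem for Lie groupoids}

\subsection{Immersions in a Hilbert space}

\begin{definition}\label{def:imm}
An \emph{immersive action} of a pair $(G,L)$ on $E$ is a continuous morphism $G\to\Isom(E)$, written $\gamma w=\pi(\gamma)w+b(\gamma)$, such that:
\begin{enumerate}
\item $b$ vanishes on $L$;
\item $b$ is of class $C^2$ along the fibres $G^x$, and these derivatives are continuous on $G$;
\item the derivative $\delta:A_x\to E$ of $b$ at each unit $x$ has kernel $A_xL$.
\end{enumerate}
An \emph{immersion} of $(G,L)$ in $E$ is an immersive action for which there is a given continuous map $v:M\to E$ with
\[
b(\gamma)=\pi(\gamma)v(s\gamma)-v(r\gamma).
\]
\end{definition}

We have $b(\gamma\gamma')=b(\gamma)+\pi(\gamma)b(\gamma')$. So $b$ is constant on the cosets $\gamma L$, and $b(l\gamma)=\pi(l)b(\gamma)$ for $l\in L$. Hence $\delta$ identifies $\nu$, equivariantly for $L$, with a subbundle $N\subset M\times E$. We give $\nu$ the induced metric.

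\begin{proposition}\label{prop:exist}
The pair $(G,L)$ has an immersion in each of the following cases.
\begin{enumerate}
\item $G$ is Hausdorff.
\item $L=M$, and there is a morphism $\phi$ from $G$ to a Hausdorff Lie groupoid $G'$ which is injective on isotropy Lie algebras.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Fix a smooth left Haar system. The real spaces $L^2(G^x)$ form a continuous field, on which $G$ acts by left translation.

The left action of $L$ on $G$ is free and proper, so $L\backslash G$ is a Hausdorff manifold. Choose real functions $f_n\in C_c^\infty(L\backslash G)$, $n\ge1$, whose differentials span every cotangent space, and regard them as functions on $G$. Since $L$ is proper, $r$ is proper on the support of $f_n$. So $v_n(x)=f_n|_{G^x}$ is a continuous section of the field. The associated cocycle is
\[
b_n(\gamma)(\gamma')=f_n(\gamma^{-1}\gamma')-f_n(\gamma'),\qquad\gamma'\in G^{r\gamma}.
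\]
It vanishes on $L$. It is smooth along the fibres of $r$, with continuous derivatives.

Multiply the $f_n$ by positive constants so small that $v=(v_n)$, $b=(b_n)$ and the first two fibre derivatives of $b$ converge locally uniformly in the direct sum of the fields. This is possible because $M$ and $G$ are $\sigma$-compact.

Let $X\in A_x\setminus A_xL$. Inversion carries $X$ to a vector $X^-$ which is tangent to $s^{-1}(x)$ but not to the orbit $Lx$. So $df_n(X^-)\neq0$ for some $n$. This number is the value at $\gamma'=x$ of the continuous function $db_n(X)$. Hence $\delta(X)\ne0$.

Finally, add the constant field $\ell^2$, with trivial action and zero section. By Kasparov's stabilization theorem \cite{Ka}, the resulting field is isomorphic to $M\times\ell^2$. Conditions (1)--(3) of Definition \ref{def:imm} are unaffected, since $r$ is constant in the directions of differentiation.

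(2) An embedding $v:M\to\R^n$, with $\pi$ trivial, gives a cocycle for which $\ker\delta$ is the isotropy Lie algebra. Take its direct sum with the pull-back by $\phi$ of an immersion of $G'$ relative to its unit space. The two kernels intersect in $0$.
\end{proof}

For an immersion, translation by $v(x)$ over each $x$ conjugates the affine action to the linear action $\pi$. It does so on $D\otimes\cA(E)$ and on all the algebras and modules in \eqref{eq:alpha}. Transporting the Bott map by this translation gives
\[
\beta_v:K_*\bigl((D\otimes\cS)\rtimes G\bigr)\longrightarrow K_*\bigl((D\otimes\cA(E))\rtimes G\bigr),
\]
where $G$ acts affinely on $E$. By Theorem \ref{thm:bott}, $\beta_v$ is an isomorphism, and
\begin{equation}\label{eq:inv}
\beta_v^{-1}=\alpha .
\end{equation}

\subsection{The transversal and its tubes}

Fix an immersive action. Put
\[
Z=M\times\hat E,\qquad\cG=G\ltimes Z,\qquad\cB=D\otimes\cA(E).
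\]
Then $\cB$ is a $\cG$-algebra and $\cB\rtimes\cG=\cB\rtimes G$. We write the arrows of $\cG$ as $(\gamma,\zeta)$, with source $\zeta$ and range $\gamma\zeta$. The \emph{transversal} is the closed $L$-invariant set
\[
T_\infty=\{(x,\zeta)\in Z: y\perp N_x\}.
\]
It contains $M$ as the set where $\rho=0$.

\begin{definition}
A \emph{tube} is an open neighbourhood $Y$ of $M$ in $G\times_MT_\infty\subset\cG$ such that:
\begin{enumerate}
\item $Y$ is invariant under right multiplication by $L\ltimes T_\infty$;
\item the range map $r:Y\to Z$ is open;
\item the nonempty fibres of $r:Y\to Z$ are the orbits of $L\ltimes T_\infty$.
\end{enumerate}
\end{definition}

An invariant open neighbourhood of $M$ inside a tube is again a tube. In particular the intersection of two tubes is a tube.

\begin{lemma}\label{lem:tube}
Tubes exist.
\end{lemma}

\begin{proof}
Put $\psi=b\circ\exp$. Its fibre derivative at $0_x$ is the isometry $\delta$. Choose a continuous function $\kappa:M\to(0,\infty)$ such that, for $X\in\nu_x$ with $|X|<\kappa(x)$, the point $\exp X$ is defined and
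\[
\tfrac12|W|\le|d\psi_X(W)|\le2|W|\quad(W\in\nu_x),\qquad\kappa(x)\,\|d^2\psi_X\|\le\tfrac1{40}.
\]

On this set the map $(X,l)\mapsto\exp(X)\,l$ is a local diffeomorphism. Indeed, it is a map over $M$ between manifolds of the same dimension. If its differential kills a vector $(\dot X,\dot l)$ tangent to a fibre, then applying $db$ gives $d\psi_X(\dot X)=0$. Hence $\dot X=0$, and then $\dot l=0$. So the image $\Omega$ of this map is open in $G$. Put
\[
Y=\{(\gamma,\zeta)\in G\times_MT_\infty:\gamma\in\Omega,\ \rho(\zeta)<\kappa(r\gamma)^2\}.
\]
This is an invariant open neighbourhood of $M$.

For $\zeta\in Z$ over $x$, consider the function
\[
F_\zeta(X)=d(\zeta,\psi(X))^2=\rho\bigl(\exp(X)^{-1}\zeta\bigr),\qquad X\in\nu_x,\quad|X|<\kappa(x).
\]
Let $\gamma=\exp X$. By the cocycle identity, $db$ maps $T_\gamma G^x$ onto $\pi(\gamma)N_{s\gamma}$. Comparing dimensions, this space equals $d\psi_X(\nu_x)$. The $y$-component of $\gamma^{-1}\zeta$ is $\pi(\gamma)^{-1}(y-\psi(X))$. Therefore
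\begin{equation}\label{eq:crit}
\exp(X)^{-1}\zeta\in T_\infty\iff X\text{ is a critical point of }F_\zeta .
\end{equation}

Suppose that $\zeta\in r(Y)$. Then $F_\zeta(X_0)<\kappa(x)^2$ for some $X_0$, and \eqref{eq:dist} gives $|y|<3\kappa(x)$. So $|\psi(X)-y|<5\kappa(x)$ on the whole ball, and
\[
\tfrac12\,d^2F_\zeta(W,W)=|d\psi_X(W)|^2+\langle\psi(X)-y,\,d^2\psi_X(W,W)\rangle\ge\tfrac18|W|^2 .
\]
Thus $F_\zeta$ is strictly convex and has only one critical point. By \eqref{eq:crit}, the fibre of $Y$ over $\zeta$ is a single orbit.

It remains to see that $r(Y')$ is open for each open $Y'\subset Y$. The saturation of $Y'$ is open and has the same image, so we may assume that $Y'$ is invariant. A point $\zeta_0\in r(Y')$ is then the range of an element $(\exp X_0,\exp(X_0)^{-1}\zeta_0)$ of $Y'$, and $X_0$ is the strict minimum of $F_{\zeta_0}$. The function $F$ is jointly continuous in $(\zeta,X)$. Compare its values at the centre and on the boundary of a small ball around $X_0$, in a local trivialization of $\nu$. This shows that, for $\zeta$ close to $\zeta_0$, the function $F_\zeta$ has a local minimum $X$ close to $X_0$. By \eqref{eq:crit}, $(\exp X,\exp(X)^{-1}\zeta)$ lies in $G\times_MT_\infty$. For $\zeta$ close enough to $\zeta_0$ it lies in $Y'$.
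\end{proof}

\begin{lemma}\label{lem:morita}
Let $Y$ be a tube. Then $T=s(Y)$ is an $L$-invariant open neighbourhood of $M$ in $T_\infty$, the set $\cU=YY^{-1}$ is an open subgroupoid of $\cG$, and $Y$ is a $(\cU,L\ltimes T)$-equivalence.
\end{lemma}

\begin{proof}
The map $s:G\times_MT_\infty\to T_\infty$ is open, which gives the first claim. By the definition of a tube, $Y^{-1}Y=L\ltimes T$ and $YY^{-1}Y=Y$. So $\cU$ is a groupoid which acts on $Y$.

The set $\{(g,g')\in\cG\times_ZY:gg'\in Y\}$ is open in $\cG\times_ZY$. The first projection of $\cG\times_ZY$ is open, because $r|_Y$ is open. The image of this set is $\cU$, so $\cU$ is open.

The two moment maps of $Y$ are open. Each groupoid acts simply transitively on the fibres of the moment map of the other. The division maps $g_1g_2^{-1}$ and $g_1^{-1}g_2$ are continuous, so both actions are proper.
\end{proof}

\subsection{The topological index}

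We identify $N$ with $\nu^*$ by
\begin{equation}\label{eq:sign}
\xi\longmapsto-\langle\xi,\delta(\cdot)\rangle .
\end{equation}
The sign is there because we realize $A$ along the fibres of $r$. For a pair groupoid, \eqref{eq:sign} makes $\xi$ the usual variable of symbols.

Let $\cA_N$ be the algebra of sections of the bundle with fibres $\cA(N_x)$. By Lemma \ref{lem:cont}, the inclusions $N_x\subset E$ define an $L$-equivariant homomorphism $\cA_N\to C_0(M,\cA(E))$. It is linear over $C_0(N)$, where $Z$ maps to $N$ by projecting $y$ orthogonally to $N_x$. The preimage of the zero section is $T_\infty$. Restricting to the zero section, we get a homomorphism
\[
C_0(iN,\End\Lambda_N)\otimes\cS\longrightarrow C_0(M,\cA(E))|_{T_\infty}.
\]
Let $\Pi$ be the projection of $\Lambda_N$ onto $\Lambda_N^0$. We compose with $h\mapsto h\,\Pi$, use \eqref{eq:sign}, and tensor with $D$. The result is an $L$-equivariant homomorphism
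\[
\vartheta:D\otimes_MC_0(\nu^*)\otimes\cS\longrightarrow\cB|_{T_\infty}.
\]
In formulas, it sends $h\otimes f$ to $h(\xi)\,\Pi\otimes f(c_{N^\perp}+\tau\ve_{N^\perp})$. This is multiplication by the Thom class of $N^\perp\otimes\C$.

Let $Y$, $T$, $\cU$ be as in Lemma \ref{lem:morita}. There is an $L$-invariant continuous function $\chi>0$ on $M$ such that
\[
T_\chi=\{(x,\zeta)\in T_\infty:\rho<\chi(x)\}\subset T .
\]
Indeed, a constant works near each point of $M$, because the sets $\{\rho\le c\}$ are compact and shrink to a point. The same constant works on the saturation of that neighbourhood. One then uses a partition of unity on $M/L$, which is paracompact since $L$ is proper.

The groupoid $L$ acts linearly on $E$, and dilations preserve $T_\infty$. By \eqref{eq:polar}, the quotient of $\cB|_{T_\infty}$ by $\cB|_{T_\chi}$ is therefore a cone. So we may define
\[
\Thom:K^*_L(\nu^*;D\otimes\cS)\xrightarrow{\ \vartheta_*\ }K_*(\cB|_{T_\infty}\rtimes L)\cong K_*(\cB|_{T_\chi}\rtimes L)\longrightarrow K_*(\cB|_T\rtimes L),
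\]
and then
\[
\Theta:K^*_L(\nu^*;D\otimes\cS)\xrightarrow{\ \Thom\ }K_*(\cB|_T\rtimes L)\xrightarrow[\cong]{\ \cM\ }K_*(\cB\rtimes\cU)\xrightarrow{\ j_!\ }K_*(\cB\rtimes G).
\]

\begin{lemma}\label{lem:nat}
The map $\Theta$ does not depend on $Y$ or on $\chi$. It commutes with restriction to closed $G$-invariant submanifolds of $M$.
\end{lemma}

\begin{proof}
By the naturality of $\cM$, the map does not change when $\chi$ or $Y$ is replaced by a smaller one. Any two choices have a common smaller one. A tube restricts to a tube over a closed invariant submanifold, and each map in the definition of $\Theta$ commutes with this restriction.
\end{proof}

\begin{definition}\label{def:top}
Given an immersion of $(G,L)$, the \emph{topological index} is
\[
\Ind_t=\beta_v^{-1}\circ j_!\circ\cM\circ\Thom:K^*_L(\nu^*;D)\longrightarrow K_*(D\rtimes G).
\]
Here the suspension $\cS$, which is present at both ends, has been cancelled. For $L=M$ and $D=D_\sigma$ we call it the \emph{twisted topological index} of $(G,\sigma)$.
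\end{definition}

\begin{example}
Let $G$ be the holonomy groupoid of $(M,F)$ and let $L=M$. Take $E=\R^n$ with $\pi$ trivial and $v$ an embedding. Then $\cA(E)$ is a matrix algebra over $C_0(\C^n\times\R)$. Apart from the suspension variable, $T_\infty$ is the normal bundle to the leaves in $\C^n$, namely $F^*\oplus(F^\perp\otimes\C)$. The map $\vartheta_*$ is the Thom isomorphism, $\cU$ is the fibrewise pair groupoid of a tubular neighbourhood of $T$, and $\beta_v$ is the classical Bott map. So Definition \ref{def:top} is the construction of \cite{CS,CW1} for the embedding $M\subset\R^n\subset\C^n$, with orientations fixed as in \cite{AS}.
\end{example}

\subsection{The case of a vector bundle}

\begin{proposition}\label{prop:flat}
Let $G=\nu\rtimes L$, with an immersive action of the form $(X,l)w=\pi(l)w+\delta(X)$, and suppose that $\nu$ acts trivially on $D$. Then
\[
\alpha\circ\Theta:K^*_L(\nu^*;D\otimes\cS)\longrightarrow K_*\bigl((D\otimes\cS)\rtimes G\bigr)
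\]
is the inverse of the Fourier isomorphism.
\end{proposition}

\begin{proof}
We identify $\nu$ with $N$ by $\delta$.

\emph{Step 1: reduction to finite dimensions.} Translation gives a homeomorphism $N\times_MT_\infty\to Z$. So all of $G\times_MT_\infty$ is a tube, with $T=T_\infty$ and $\cU=\cG$. The isomorphism $\cM$ is then the one given by the equivalence between $G\ltimes N$ and $L$, applied to the $G\ltimes N$-algebra $\cB$. It is natural for the $G$-equivariant homomorphism $D\otimes_M\cA_N\to\cB$. So, for $u\in K^*_L(\nu^*;D\otimes\cS)$, the class $\Theta(u)$ is the image of the class
\[
\Theta_N(u)=\cM(u\,\Pi)\in K_*\bigl((D\otimes_M\cA_N)\rtimes G\bigr).
\]

Let $\cQ_N$ be the algebra of sections of the bundle with fibres $\cQ(N_x,0)$. It maps $G$-equivariantly to $C_0(M,\cQ(E,0))$. At $\hbar=1$, on the ideal $\tau^2<2$, this map is induced by the equivariant isometric embedding $\cF(N_x)\to\cF_1$. It is therefore compatible with the Morita equivalence in \eqref{eq:alpha}.

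So we can compute $\alpha\Theta(u)$ as follows. We lift $\Theta_N(u)$ to $(D\otimes_M\cQ_N)\rtimes G$, evaluate at $\hbar=1$, and apply the Morita equivalence given by the $G$-Hilbert bundle $\cF(N)$.

\emph{Step 2: the crossed product by translations.} Let $V$ be a finite dimensional Euclidean space. For $X\in V$ let $U_X$ be the translation $(U_X\phi)(y)=\phi(y-X)$ on $L^2V$. Let $\lambda_X$ be the canonical unitary multiplier of $\cT(V)\rtimes V$. We claim that
\begin{equation}\label{eq:iso}
\varphi(y)h(\hbar p)\longmapsto\varphi(y)h(\theta+\hbar p),\qquad\lambda_X\longmapsto U_X\qquad(\theta\in V)
\end{equation}
defines an $O(V)$-equivariant isomorphism
\[
\cT(V)\rtimes V\cong C_0\bigl(V\times[0,1],\cK(L^2V)\bigr).
\]
Indeed, the left side is the crossed product of $C_0(V\times[0,1])$ by $V\oplus V$, where $(X',X)$ acts by $y\mapsto y+\hbar X'+X$. In the group coordinates $(X',X+\hbar X')$, the first factor acts trivially and the second by translations. The Fourier transform in the first factor and the Stone--von Neumann isomorphism in the second give \eqref{eq:iso}.

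We form the crossed product by $N\rtimes L$ in two stages \cite{BM}, and apply \eqref{eq:iso} in each fibre of $N$. This gives
\[
(D\otimes_M\cQ_N)\rtimes G\cong C([0,1],R),\qquad
R=\bigl(D\otimes_MC_0(N)\otimes_M\cK(\cF(N))\otimes\cS\bigr)\rtimes L .
\]
Identify $\theta\in N$ with a covector by \eqref{eq:sign}. The $L$-Hilbert bundle $\cF(N)=L^2(N)\otimes\Lambda_N$ gives a Morita isomorphism $m:K^*_L(\nu^*;D\otimes\cS)\to K_*(R)$. We examine the constant family with value $m(u)$.

\emph{Step 3: the two ends.} At $\hbar=0$ we have $\theta=\xi$, and \eqref{eq:iso} is the left action on the bimodule which defines $\cM$. Thus $\cM$ is the Morita isomorphism given by $L^2(N)$. Multiplication by the invariant rank one projection $\Pi$ is the Morita isomorphism given by $\Lambda_N$. So $\Theta_N(u)=m(u)$, and the constant family is the required lift.

At $\hbar=1$ we conjugate \eqref{eq:iso} by the $L$-invariant unitary multiplier $e^{i\langle\theta,y\rangle}$. This does not change the map in K-theory. The isomorphism becomes
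\[
k\longmapsto k\quad(k\in\cK(L^2V)),\qquad\lambda_X\longmapsto e^{i\langle\theta,X\rangle}U_X .
\]
This is the map $k\mapsto k\otimes1$, $\lambda_X\mapsto U_X\otimes\lambda_X$, which implements the equivariant Morita equivalence of Step 1, followed by $\lambda_X\mapsto e^{i\langle\theta,X\rangle}$ in the second factor. By \eqref{eq:sign} the latter map is the Fourier transform. Hence $m(\mathrm{Fourier}(\alpha\Theta(u)))=m(u)$, and the proposition follows.
\end{proof}

\subsection{The index theorem}

\begin{theorem}\label{thm:main}
Let $(G,L)$ be a pair with an immersion in a Hilbert space $E$, and let $D$ be a $G$-algebra. Then
\[
\Ind_a=\Ind_t:K^*_L(\nu^*;D)\longrightarrow K_*(D\rtimes G).
\]
In particular, $\Ind_t$ does not depend on the immersion.
\end{theorem}

\begin{proof}
We let the pair $(G^T,L\times\R)$ act on $E$. The linear part is the pull-back of $\pi$ by $G^T\to G$. The translation part is
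\[
b^T(\gamma,t)=\frac{b(\gamma)}t\quad(t\neq0),\qquad b^T(X,l,0)=\delta(X).
\]
This is a cocycle for each $t$; at $t=0$ this is the $L$-equivariance of $\delta$. It vanishes on $L\times\R$. In the charts \eqref{eq:chart}, with $\psi=b\circ\exp$, it is the function
\[
\frac{\psi(tX)}t=\int_0^1d\psi_{t'tX}(X)\,dt' .
\]
Its first two derivatives in $X$ are $d\psi_{tX}$ and $t\,d^2\psi_{tX}$. All three are continuous at $t=0$, and the first derivative at $X=0$ is $\delta$ for every $t$. So the action is immersive, and its bundle $N$ does not depend on $t$.

The maps $\Theta$ and $\alpha$ are defined for all immersive actions. We apply them to $G^T$, with coefficients in $D[0,1]$. Let $u\in K^*_L(\nu^*;D\otimes\cS)$, let $\tilde u$ be the corresponding constant family over $[0,1]$, and put
\[
w=\alpha\,\Theta(\tilde u)\in K_*\bigl((D[0,1]\otimes\cS)\rtimes G^T\bigr).
\]
Both $\Theta$ and $\alpha$ commute with restriction to $t=0$ and to $t=1$.

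At $t=0$, Proposition \ref{prop:flat} gives $(\ev_0)_*w=\mathrm{Fourier}^{-1}(u)$. By the definition of the analytic index, $(\ev_1)_*w=\Ind_a(u)$.

At $t=1$ the action is the given immersion. By \eqref{eq:inv},
\[
(\ev_1)_*w=\alpha\,\Theta(u)=\beta_v^{-1}\Theta(u)=\Ind_t(u).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Combine Theorem \ref{thm:main} with Proposition \ref{prop:exist}. For Theorem \ref{thm:A} take $L=M$ and $D=D_\sigma$. In Proposition \ref{prop:exist}(2) one takes $\phi$ to be the identity if $G$ is Hausdorff, and the morphism to a point if the anchor is injective.
\end{proof}

\section{Wrong way maps for proper actions}

Let $G$ be a Hausdorff Lie groupoid. Let $P$ be a Hausdorff manifold with a smooth proper action of $G$, whose moment map $f:P\to M$ is a submersion. Let $T^vP=\ker df$. The fibrewise tangent groupoid of $P$ deforms $T^vP$ to $P\times_MP$, and $G$ acts on it. It defines the \emph{equivariant family index}
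\[
\Ind_f:K_*\bigl((D\otimes_MC_0((T^vP)^*))\rtimes G\bigr)\longrightarrow K_*(D\rtimes G)
\]
of \cite[II.10]{Co} and \cite{CW2}. This map is the index of a pair. Put
\[
G_P=P\times_MG\times_MP,\qquad L=\{(\gamma p,\gamma,p)\}\cong G\ltimes P .
\]
Then $(G_P,L)$ is a pair with $\nu=T^vP$. Its deformation groupoid is the crossed product of the fibrewise tangent groupoid by $G$. The groupoid $G_P$ is equivalent to the restriction of $G$ to the open invariant set $f(P)$. By definition, $\Ind_f$ is the analytic index of $(G_P,L)$ with coefficients in $f^*D$, followed by this Morita equivalence $\cM_f$ and by the open inclusion $j_f$. Theorem \ref{thm:B} therefore gives the following.

\begin{corollary}\label{cor:family}
For every such $P$ and every $G$-algebra $D$,
\[
\Ind_f=(j_f)_!\circ\cM_f\circ\Ind_{t,(G_P,L)} .
\]
\end{corollary}

If $G$ acts orthogonally on $E$ and $v:P\to M\times E$ is a smooth equivariant fibrewise immersion, then $v$ defines an immersion of $(G_P,L)$. So Corollary \ref{cor:family} extends the embedding formula of Atiyah and Singer, with a Hilbert space in place of a finite dimensional representation.

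\begin{example}
Let $G$ be the bundle of groups over the circle with fibre $\mathbb T^2$ and hyperbolic monodromy, and let $P=G$. This is the example of \cite{EM}. The tori act trivially on every equivariant vector bundle over the circle, so $P$ embeds in none of them. Corollary \ref{cor:family} gives a topological index which computes the equivariant index of the fibrewise Dolbeault operator.
\end{example}

\begin{example}
Let $G$ be a connected Lie group and $L$ a maximal compact subgroup. The analytic index of $(G,L)$ is Dirac induction, in the form given in \cite[II.10]{Co}. It becomes an isomorphism onto $K_*(C^*_r(G))$ by \cite{CEN}. Hence every class in $K_*(C^*_r(G))$ is a topological index, obtained from a tube around an orbit in a multiple of the regular representation.
\end{example}

\begin{example}
The twisted geometric assembly map of \cite{CW2} sends a cycle on $P$ to its pushforward by $f$. This pushforward is a twisted Thom isomorphism for $T^vP$ followed by $\Ind_f$, with $D=D_\sigma$. So for a Hausdorff Lie groupoid this assembly map is composed of Thom maps, Morita equivalences, open inclusions and an inverse Bott map.
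\end{example}

\section{Further developments}\label{sec:further}

Infinite dimensional spaces cannot be avoided in this method. Every isometric action of $SL_2(\R)$ on a finite dimensional Euclidean space is trivial, so this group has no immersion in such a space.

Some hypothesis is needed for non-Hausdorff groupoids. Let $G\rightrightarrows\R$ be the quotient of the bundle of groups $\R\times\R$ whose fibre is $\R/\Z$ over $x>0$, is $\R/\sqrt2\,\Z$ over $x<0$, and is $\R$ over $x=0$. It is a Lie groupoid. A continuous map $b:G\to E$ restricts over $0$ to a function with periods $1$ and $\sqrt2$, which is constant. So the pair $(G,\R)$ has no immersive action, and our construction gives no topological index for it. Nor do we treat singular foliations whose holonomy groupoid is not a Lie groupoid.

Finally, we have proved equalities of maps in K-theory, for all coefficient algebras. We have not lifted them to equivariant $KK$-theory, where the results of \cite{CS,EM} are stated. One way to do so would be to find equivariant completely positive splittings of the extensions in Proposition \ref{prop:filt}.

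\end{document}
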